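\documentclass[12pt]{article}
\title{Absolute continuity of the density of states\\ without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ev}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

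\begin{document}

\maketitle

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$ whose potential at each site
is a Hermitian matrix that depends analytically on continuously
distributed random parameters. We prove that the density of states
measure is always absolutely continuous, in every dimension and at every
strength of the disorder. No monotonicity or nondegeneracy is assumed.
In particular, the density exists in Fr\"ohlich's model of randomly
rotated matrices, where the spectrum of a single site is not random at
all.
\end{abstract}

\section{Introduction}

A continuously distributed random potential is expected to smooth out
the spectrum of a Schr\"odinger operator. The basic result of this kind
is due to Wegner \cite{W}: if the potential is scalar and i.i.d.\ with a
bounded density, then the density of states measure has a bounded
density too. His argument works because raising the potential at one
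site pushes all eigenvalues in the same direction.

This is no longer so when the sites carry internal degrees of freedom.
An extreme example is a model of Fr\"ohlich, studied by Bourgain
\cite{B}, in which the potential at $x$ is
\begin{equation}\label{frohlich}
V(x)=U_x^*AU_x .
\end{equation}
Here $A$ is a fixed Hermitian $m\times m$ matrix and the $U_x$ are
independent Haar elements of $SU(m)$. Without hopping, the density of
states is purely atomic, so any smoothing must come from the way the
sites interact. To our knowledge it has remained open whether the
density of states of this model is absolutely continuous. We show that
it is, as a case of a theorem about all analytic matrix potentials.

\bigskip

{\bf Assumptions.} Let $d,m,k\ge1$ and $Q=[0,1]^k$. The map $F$ is real
analytic on a connected neighborhood of $Q$, and takes values in the
Hermitian $m\times m$ matrices. The random field
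$\omega\in Q^{\Z^d}$ has a translation invariant law. For each finite
$\Lambda\subset\Z^d$, the conditional law of $\omega|_\Lambda$ given the
other variables is absolutely continuous. The operator $H$ acts on
$\ell^2(\Z^d;\C^m)$ by
\begin{equation}\label{H}
(H\psi)(x)=\sum_{y\sim x}\psi(y)+F(\omega_x)\psi(x).
\end{equation}

\bigskip

The strength of the disorder is part of $F$. Euler angles put
\eqref{frohlich} in this form, with i.i.d.\ parameters of bounded
density. The assumptions also allow dependent fields, for instance a
field of classical unit spins in a translation invariant Gibbs state of
the Heisenberg model, coupled to the spin of the particle.

We write $X(x,y)$ for the $m\times m$ blocks of an operator $X$. The
density of states measure is
$$
\nu(B)=\ev\tr\one_B(H)(0,0),\qquad B\subset\R\text{ Borel}.
$$

\begin{theorem}[Absolute continuity]\label{main}
Under the assumptions above, $\nu$ is absolutely continuous with respect
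to Lebesgue measure.
\end{theorem}

Analyticity cannot be weakened to smoothness. A smooth scalar $F$ may
take just two values on the support of the law of $\omega_x$. This gives
the Anderson--Bernoulli model, whose density of states has a singular
part for $d=1$ and large disorder \cite{CKM}.

Our second theorem is quantitative. It gives the a priori bound on the
Green's function $G(z)=(H-z)^{-1}$ from which the fractional moment
method \cite{AM} starts. Say that $F$ has a \emph{constant summand} if
some nonzero vector is an eigenvector of every $F(t)$, with an
eigenvalue that does not depend on $t$. For \eqref{frohlich} this
happens only when $A$ is scalar.

\begin{theorem}[Fractional moments]\label{moments}
Suppose that the $\omega_x$ are i.i.d.\ with a bounded density and that
$F$ has no constant summand. There is a finite set $\cE\subset\R$ such
that for every compact interval $J$ disjoint from $\cE$ there are
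$s\in(0,1)$ and $C<\infty$ with
$$
\ev\,\|G(E+i\eta)(x,y)\|^s\le C
\qquad\text{for all }x,y\in\Z^d,\ E\in J,\ \eta>0.
$$
Moreover, $\nu(I)\le C|I|^s$ for all intervals $I\subset J$.
\end{theorem}

We do not prove that the density in Theorem \ref{main} is locally
bounded, and the exponent $s$ is not explicit. The proofs also use that
the hopping in \eqref{H} is scalar and that each parameter acts at a
single site. This leaves the following problem.

\begin{question}
Let a translation covariant operator of finite range on $\Z^d$ depend
locally and analytically on i.i.d.\ parameters with a density. Can its
density of states have a singular continuous part?
\end{question}

Both theorems rest on one notion. A solution $\psi$ of $H\psi=E\psi$,
not necessarily square summable, is called \emph{critical} if
\begin{equation}\label{critical}
\ip{\psi(x)}{\partial_iF(\omega_x)\psi(x)}=0
\qquad\text{for all }x\text{ and }1\le i\le k.
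\end{equation}
For an eigenfunction of a simple isolated eigenvalue, this says that the
eigenvalue does not move to first order when any parameter is changed.
In Section \ref{s.averaging} we show that a singular part of $\nu$ would
produce critical solutions. We then rule these out in two steps. Section
\ref{s.algebra} shows, by a computation with Poisson brackets, that no
nonzero initial data give a critical solution for \emph{every}
potential. Section \ref{s.box} passes from every potential to a
\emph{typical} one, using that a solution in a box has far fewer degrees
of freedom than there are parameters near its support. The two theorems
are deduced in Sections \ref{s.ac} and \ref{s.moments}.

Earlier results on matrix potentials give weaker regularity or need more
structure. The general argument of Craig and Simon \cite{CS} gives
log-H\"older continuity. For \eqref{frohlich}, Bourgain \cite{B} used
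subharmonicity to prove a volume dependent Wegner estimate, and
localization near the spectral edges. Elgart, Shamis and Sodin
\cite{ESS} proved H\"older continuity and localization at large disorder
for $F(t)=tA+B$ with $A$ invertible. Their motivation was Spencer's
model
$F(t)=\left(\begin{smallmatrix}t&a\\a&-t\end{smallmatrix}\right)$.
Theorem \ref{main} applies to it at any disorder, but does not give the
H\"older exponent $1/2$ conjectured by Spencer. The same paper reports
an unpublished argument of Bourgain for H\"older continuity in a class
of models that contains \eqref{frohlich}, so the last claim of Theorem
\ref{moments} overlaps with that work. Elgart and Schmidt \cite{ES}
proved Wegner estimates under a richness condition on the law at one
site, and point out that it does not adequately cover \eqref{frohlich}.
Other approaches recover a form of monotonicity in a restricted range of
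energies or parameters \cite{HK,KMM}. For the large $m$ limit of
\eqref{frohlich}, see \cite{NS}.

Two of our ideas have precedents in other settings. Erd\H{o}s and Hasler
\cite{EH} treated random magnetic fields by showing that the gradient of
an eigenvalue cannot vanish, although it has no sign. The use of
quotients of transfer matrices to generate a large Lie algebra goes back
to Goldsheid and Margulis \cite{GM}.

\section{Averaging over one parameter}\label{s.averaging}

Here we prove a substitute for spectral averaging that needs no sign
condition. It relies on two known facts.

The first concerns boundary values. Let $\sigma$ be a finite positive
measure on $\R$, let $f\in L^1(\sigma)$, and let $z\to E$
nontangentially in the upper half plane. The ratio of the Poisson
integrals of $f\sigma$ and $\sigma$ tends to $f(E)$ for
$\sigma$-a.e.\ $E$ \cite{D}. By Poltoratski's theorem \cite{P}, the
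ratio of their Cauchy transforms tends to $f(E)$ for a.e.\ $E$ with
respect to the singular part of $\sigma$.

The second is a case of the uniform finiteness theorem for globally
subanalytic families; see \cite{DM}.

\begin{lemma}[Uniform finiteness]\label{finite}
Let $\Phi(a,t)$ be a real polynomial in $a\in\R^n$ and in the real and
imaginary parts of the entries of
$F(t),\partial_1F(t),\dots,\partial_kF(t)$. Then
$\{t\in Q:\Phi(a,t)>0\}$ meets each line parallel to a coordinate axis
in at most $C$ intervals, with $C$ independent of $a$ and of the line.
\end{lemma}

Fix a site $x$ and an index $i$, and freeze all parameters except the
$i$th coordinate of $\omega_x$, which we call $t\in[0,1]$. A dot denotes
the derivative in $t$. Put
$$
M_t(B)=\one_B(H)(x,x),\qquad \sigma_t=\tr M_t,\qquad
w_t=dM_t/d\sigma_t .
$$
Thus $w_t(E)$ is a positive semidefinite matrix of trace one.

\begin{lemma}\label{averaging}
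Let $N\subset\R$ be a Borel set of Lebesgue measure zero. For a.e.\ $t$,
$$
w_t(E)\,\dot F\,w_t(E)=0\qquad\text{for $\sigma_t$-a.e.\ }E\in N.
$$
\end{lemma}

The formula of Birman and Solomyak \cite{BS} controls the trace of
$w_t\dot F$, in which terms of opposite signs may cancel. We need the
whole matrix. For averaging of matrix measures along a positive definite
direction, see \cite{LT}.

\begin{proof}
Let $K_t(z)=G(z)(x,x)$, the Cauchy transform of $M_t$, and let
$g=\tr K$. By the Schur complement formula,
$K_t(z)=(F(\omega_x)+\Gamma(z))^{-1}$ with $\Gamma(z)$ independent of
$t$. In particular, $\dot K=-K\dot FK$. Fix a nonzero $v\in\C^m$ and set
$\varphi_t(z)=\ip v{K_t(z)v}$. Its argument lies in $(0,\pi)$, and
$$
\partial_t\arg\varphi=\im(\dot\varphi\bar\varphi)/|\varphi|^2 .
$$
After clearing denominators, Lemma \ref{finite} applies to this
expression, with the entries of $\Gamma$ as parameters. So
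$\arg\varphi_t(z)$ has a bounded number of intervals of monotonicity,
and
\begin{equation}\label{variation}
\int_0^1|\partial_t\arg\varphi_t(z)|\,dt\le C
\qquad\text{whenever }\im z>0.
\end{equation}

Now fix $t$. Write $K=X+iY$ with $X,Y$ Hermitian, and $g=a+ib$. Since
$\sigma_t|_N$ is singular, for $\sigma_t$-a.e.\ $E\in N$ we have
$K/g\to w$ and $Y/b\to w$ as $z\to E$ nontangentially, where $w=w_t(E)$.
Hence
$$
X=aw+o(|g|),\qquad Y=bw+o(b).
$$
Suppose that $\kappa=\ip v{w\dot Fwv}$ is nonzero. Then $wv\ne0$, so
$\rho=\ip v{wv}$ is positive. From
$K\dot FK=X\dot FX-Y\dot FY+i(X\dot FY+Y\dot FX)$ we get
\begin{align*}
-\re\dot\varphi&=\kappa(a^2-b^2)+o(|g|^2),&
\re\varphi&=\rho a+o(|g|),\\
-\im\dot\varphi&=2\kappa ab+o(|g|b),&
\im\varphi&=\rho b+o(b).
\end{align*}
It follows that
$-\im(\dot\varphi\bar\varphi)=\kappa\rho\,b|g|^2+o(b|g|^2)$, and so
\begin{equation}\label{ratio}
\frac{\partial_t\arg\varphi_t(z)}{\im g_t(z)}
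\longrightarrow-\frac\kappa\rho\ne0 .
\end{equation}

Let $A_n(t)$ be the set of $E$ such that
$$
\im g_t(z)\le n\,|\partial_t\arg\varphi_t(z)|
\qquad\text{whenever }|\re z-E|\le\im z\text{ and }0<\im z\le1/n .
$$
This is a closed condition on $(t,E)$. By \eqref{ratio},
$\sigma_t$-a.e.\ $E\in N$ with $\kappa\ne0$ belongs to some $A_n(t)$.
Let $I=[E_0-\eta,E_0+\eta]$ with $\eta\le1/n$, and put $z=E_0+i\eta$. If
$I$ meets $A_n(t)$, then
$$
\sigma_t(I)\le2\eta\im g_t(z)\le n|I|\,|\partial_t\arg\varphi_t(z)|.
$$
Together with \eqref{variation}, this gives
$\int_0^1\sigma_t(I\cap A_n(t))\,dt\le Cn|I|$. So the measure
$B\mapsto\int_0^1\sigma_t(B\cap A_n(t))\,dt$ is absolutely continuous,
and it vanishes on $N$. Thus for a.e.\ $t$ we have $\kappa=0$ at
$\sigma_t$-a.e.\ $E\in N$. Letting $v$ run through a countable dense set
finishes the proof, as $w\dot Fw$ is Hermitian.
\end{proof}

\begin{proposition}\label{singular}
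Let $N$ be a Borel set of Lebesgue measure zero with $\nu(N)>0$. With
positive probability there are $E\in N$ and a critical solution $\psi$
of $H\psi=E\psi$ with $\psi(0)\ne0$.
\end{proposition}

\begin{proof}
Let $\sigma^x(B)=\tr\one_B(H)(x,x)$ and $\tau=\sum_xc_x\sigma^x$, where
the $c_x$ are positive and summable. Let $W_E(x,y)$ be the density of
$B\mapsto\one_B(H)(x,y)$ with respect to $\tau$. For $\tau$-a.e.\ $E$,
the kernel $W_E$ is positive semidefinite and its columns solve
$H\psi=E\psi$.

Each coordinate of $\omega$ has an absolutely continuous law given the
others. So Lemma \ref{averaging} and Fubini's theorem show that almost
surely, for $\tau$-a.e.\ $E\in N$,
$$
W_E(x,x)\,\partial_iF(\omega_x)\,W_E(x,x)=0\qquad\text{for all }x,i.
$$
(There is no problem with measurability, since $w$ can be defined as the
limit of $Y/b$.) Positivity implies that the range of $W_E(x,0)$ is
contained in that of $W_E(x,x)$. Hence $\psi=W_E(\cdot,0)v$ is critical
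for every $v\in\C^m$. Finally, $\sigma^0(N)>0$ with positive
probability, and $W_E(0,0)\ne0$ for $\sigma^0$-a.e.\ $E$.
\end{proof}

\section{A Lie algebra of quadratic forms}\label{s.algebra}

In this section and the next, $F$ is nonconstant and \emph{irreducible}:
the only subspaces of $\C^m$ invariant under all $F(t)$ are $0$ and
$\C^m$. We regard the first coordinate of $\Z^d$ as time, and study the
initial data whose evolution is critical for every choice of the
potential.

Initial data are pairs $(p,r)$ of functions from $\Z^{d-1}$ to $\C^m$,
which stand for the values on two consecutive layers. For $d=1$ each
layer is a single point. A \emph{row} $v$ assigns a Hermitian matrix
$v_u$ to each $u\in\Z^{d-1}$. With $\Delta'$ the adjacency operator of
$\Z^{d-1}$, the transfer map through $v$ at energy $E$ and its inverse
are
\begin{align*}
T_v(p,r)&=\big(r,\,(E-v-\Delta')r-p\big),\\
T_v^{-1}(p,r)&=\big((E-v-\Delta')p-r,\,p\big).
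\end{align*}
For a Hermitian matrix $B$, define the quadratic form
$q_B(p,r)=\ip{r_0}{Br_0}$.

Choose a finite set $\cV\subset F(Q)$ with the same affine span as
$F(Q)$, and let
$$
\cF_0=\{q_A:A\in\cV-\cV\}.
$$
Let $\cF_{j+1}$ consist of the forms in $\cF_j$, their compositions with
the unit shifts of $\Z^{d-1}$, and their compositions with the maps
$T_v^{\pm1}$ for rows with values in $\cV$. A form in $\cF_j$ involves
only the $p_u,r_u$ with $|u|_\infty\le j$. So $\cF_j$ is a finite list
of real quadratic forms, whose coefficients are polynomials in $E$. Let
$Z_j(E)$ be their common zero set. The result of this section is the
following.

\begin{proposition}\label{algebra}
There are an integer $j_0$ and a finite set $\cE\subset\R$ such that
$r_0=0$ on $Z_{j_0}(E)$ for every real $E\notin\cE$.
\end{proposition}

Let $\fg=\fg(E)$ be the real linear span of $\bigcup_j\cF_j$. View
$\C^m$ as a real Euclidean space, with product $\re\ip\cdot\cdot$, and
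consider the Poisson bracket
$$
\{f,h\}=\sum_u\big(\nabla_{p_u}f\cdot\nabla_{r_u}h
-\nabla_{r_u}f\cdot\nabla_{p_u}h\big).
$$
The shifts preserve it. So do the maps $T_v$, because $E-v-\Delta'$ is
symmetric.

\begin{lemma}\label{lie}
The space $\fg$ is closed under the Poisson bracket.
\end{lemma}

\begin{proof}
Let $A\in\cV-\cV$. Take rows $v,v'$ with values in $\cV$ that agree away
from $0$ and satisfy $v_0-v'_0=A$. The map $S=T_{v'}^{-1}T_v$ replaces
$p_0$ by $p_0+Ar_0$ and changes nothing else. For $f\in\fg$, the forms
$f\circ S^n$ lie in $\fg$ and depend polynomially on $n$. The
coefficient of $n$ is $\frac12\{f,q_A\}$, so $\{f,q_A\}\in\fg$.

Each element of $\cF_j$ equals $q_A\circ\Theta$ for such an $A$ and a
product $\Theta$ of shifts and maps $T_v^{\pm1}$. Composition with
$\Theta^{\pm1}$ preserves $\fg$, and therefore
$\{f,q_A\circ\Theta\}=\{f\circ\Theta^{-1},q_A\}\circ\Theta\in\fg$.
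\end{proof}

All the nonzero forms in $\cF_0$ may be indefinite. The next lemma finds
a semidefinite form among their brackets.

\begin{lemma}\label{positive}
Let $A\in\cV-\cV$ be nonzero, and let $P$ be the orthogonal projection
onto its range. If $E>\max_Q\|F\|$, then $q_P\in\fg(E)$.
\end{lemma}

\begin{proof}
Fix a row $v$ with values in $\cV$. Let $\cJ$ be the real vector space
of Hermitian $B$ with $q_B\in\fg$. For $B\in\cJ$, the form
$q^-_B=\ip{p_0}{Bp_0}=q_B\circ T_v^{-1}$ also lies in $\fg$. We have
$$
\{q_B^-,q_{B'}\}=4\re\ip{Bp_0}{B'r_0},\qquad
\big\{\{q_B^-,q_{B'}\},q_{B'}\big\}=8\,q_{B'BB'} .
$$
By Lemma \ref{lie}, $\cJ$ contains every odd real polynomial in any of
its elements. In particular it contains the pseudoinverse $A^+$ of $A$.
Since $AA^+=P$, we obtain
$$
h:=\re\ip{p_0}{Pr_0}=\tfrac14\{q_A^-,q_{A^+}\}\in\fg .
$$
Then $\fg$ also contains
$$
f:=h\circ T_v+h
=\re\Big\langle Pr_0,\ (E-v_0)r_0-\sum_{u\sim0}r_u\Big\rangle .
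$$
Put $B=P(E-v_0)P$. Splitting $r_0$ into $Pr_0$ and $(1-P)r_0$ gives
$f=q_B+f_1$, where $q_B$ is homogeneous of degree two in $Pr_0$ and
$f_1$ is homogeneous of degree one. On functions of $r$ alone,
$\{h,\cdot\}$ is the Euler operator $Pr_0\cdot\nabla_{r_0}$. Hence
$$
q_B=\{h,f\}-f\in\fg .
$$
Since $E>\|v_0\|$, the matrix $B$ is positive semidefinite and has the
same range as $P$. So $P$ is an odd polynomial in $B$, and $P\in\cJ$.
\end{proof}

Although the lemma concerns only large $E$, the polynomial dependence on
$E$ carries it over to all but finitely many energies.

\begin{proof}[Proof of Proposition \ref{algebra}]
As $F$ is nonconstant, there is a nonzero $A\in\cV-\cV$. Lemma
\ref{positive} holds for uncountably many $E$, so for some $j$ the form
$q_P$ lies in the span of $\cF_j$ for infinitely many $E$. The ranks of
the lists $\cF_j$ and $\cF_j\cup\{q_P\}$ are constant outside a finite
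set $\cE$, and hence they are equal there. Thus for $E\notin\cE$ we have
$Pr_0=0$ on $Z_j(E)$.

Suppose that a matrix $L$ satisfies $Lr_0=0$ on $Z_i(E)$, and let
$(p,r)\in Z_{i+1}(E)$. Then $Z_i(E)$ contains $(p,r)$, its unit shifts,
and $T_v^{\pm1}(p,r)$ for all rows with values in $\cV$. So $L$
annihilates $r_0$, the $r_u$ with $u\sim0$, $p_0$, and
$((E-v-\Delta')r-p)_0$. It follows that $Lv_0r_0=0$ for every
$v_0\in\cV$.

Consequently, on $Z_{j+l}(E)$ the vector $r_0$ lies in the common kernel
of the matrices $PB_1\cdots B_n$ with $0\le n\le l$ and
$B_1,\dots,B_n\in\cV$. These kernels decrease with $l$, and become
constant after at most $m$ steps. The final one is a proper subspace
invariant under $\cV$, and so under all $F(t)$. By irreducibility it is
zero, and we can take $j_0=j+m$.
\end{proof}

\section{Critical solutions in a box}\label{s.box}

We now turn Proposition \ref{algebra} into a statement about a single
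typical potential. Let $\Lambda_R=[-R,R]^d\cap\Z^d$. A \emph{solution in
$\Lambda_R$} is a function $\psi:\Lambda_R\to\C^m$ that satisfies
$H\psi=E\psi$ on $\Lambda_{R-1}$. It is critical if \eqref{critical}
holds on $\Lambda_R$.

\begin{proposition}\label{box}
There is an $R_0$ such that for Lebesgue-a.e.\
$\omega\in Q^{\Lambda_{R_0}}$ the following holds for all real
$E\notin\cE$: every critical solution in $\Lambda_{R_0}$ vanishes at the
origin.
\end{proposition}

The proof is a dimension count, for which we need a simple lemma.

\begin{lemma}\label{sard}
Let $\Phi_1,\dots,\Phi_l$ be real analytic functions of $a\in\R^n$ and
$t=(t_0,\dots,t_l)$, where each $t_i$ ranges over a connected open
subset of a Euclidean space. Assume that $l>n$ and that $\Phi_i$ does
not depend on $t_{i+1},\dots,t_l$. Consider the points $(a,t)$ at which,
for every $i$, the function $\Phi_i$ vanishes but is not identically
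zero as a function of $t_i$. Their projection to the $t$ variables has
measure zero.
\end{lemma}

\begin{proof}
At such a point, analyticity gives for each $i$ a multi-index $\alpha_i$
such that $\Psi_i=\partial_{t_i}^{\alpha_i}\Phi_i$ vanishes while
$\nabla_{t_i}\Psi_i\ne0$. As $\Psi_i$ does not depend on
$t_{i+1},\dots,t_l$, the gradients of $\Psi_1,\dots,\Psi_l$ are linearly
independent there. So the points in question lie on countably many
submanifolds of codimension $l$. Each of them has smaller dimension than
the space of the $t$ variables.
\end{proof}

Let $e$ be the first unit vector of $\Z^d$, and let $\ell=j_0+2$. Given
a solution $\psi$ in $\Lambda_R$, extended by zero, and a site
$x=(x_1,x')$, put
\begin{align*}
D_x\psi&=\big(\psi(x_1-1,x'+\cdot),\ \psi(x_1,x'+\cdot)\big),\\
B_x&=\{(x_1,x'+u):|u|_\infty\le j_0\}.
\end{align*}
For $t\in Q^{B_x}$, let $T_t$ be the transfer map of the row
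$u\mapsto F(t_{(x_1,x'+u)})$. The values of the row at $|u|_\infty>j_0$
will play no role. For $x\in\Lambda_{R-\ell}$, the \emph{tests at $x$}
are the following functions of $t\in Q^{B_x}$, in which $\psi$ and $E$
are held fixed:
$$
\text{(a) }\ip{\psi(x)}{\partial_iF(t_x)\psi(x)},\qquad
\text{(b) }f(T_tD_x\psi),\qquad
\text{(c) }f(T_t^{-1}D_{x+e}\psi).
$$
Here $1\le i\le k$ and $f\in\cF_{j_0}$. Since $\psi$ is a solution, at
$t=\omega|_{B_x}$ the tests (b) and (c) take the values $f(D_{x+e}\psi)$
and $f(D_x\psi)$. Call $x$ \emph{accidental} if some test at $x$
vanishes at $t=\omega|_{B_x}$ without vanishing identically.

\begin{lemma}\label{few}
There is a constant $C$ such that for every $R\ge\ell$ and a.e.\
$\omega\in Q^{\Lambda_R}$, every solution $\psi$ in $\Lambda_R$, at any
real energy, has at most
$$
C\big(1+|\supp\psi\setminus\Lambda_{R-2}|\big)
$$
accidental sites.
\end{lemma}

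\begin{proof}
Fix $S\subset\Lambda_R\setminus\Lambda_{R-2}$, and consider solutions
with $\supp\psi\setminus\Lambda_{R-2}=S$. Let $a=(E,\psi|_S)$, a vector
of real dimension $n=1+2m|S|$. For $y\in\Lambda_{R-2}$, the equation at
$y-e$ expresses $\psi(y)$ through values on lower layers. This recursion
makes sense for all $a$ and $\omega$. It exhibits the values of $\psi$
on the layers up to and including $x_1$ as analytic functions of $a$ and
of the parameters on the layers strictly below $x_1$.

So a test of type (a) or (b) at $x$, evaluated at $t=\omega|_{B_x}$, is
an analytic function of $a$, of $\omega|_{B_x}$, and of the parameters
on lower layers. Changing $\omega|_{B_x}$ does not alter the values of
$\psi$ that enter it. Take $n+1$ sites whose sets $B_x$ are pairwise
disjoint, order them by layer, and choose one such test at each. By
Lemma \ref{sard}, for a.e.\ $\omega$ there is no $a$ for which all these
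tests vanish accidentally. Tests of type (c) are treated in the same
way, with the recursion run downwards.

There are finitely many choices of $S$, of the sites and of the tests.
Moreover, every finite set of sites contains a fixed proportion whose
sets $B_x$ are pairwise disjoint. The bound follows.
\end{proof}

\begin{lemma}\label{many}
Let $\psi$ be a critical solution in $\Lambda_R$ with $E\notin\cE$. If
$x\in\Lambda_{R-2\ell}$ and $\psi(x)\ne0$, then there is an accidental
site $y$ with $|y-x|_1\le j_0$.
\end{lemma}

\begin{proof}
Suppose there is none. We show by induction on $j\le j_0$ that
$$
D_y\psi\in Z_j(E)\qquad\text{whenever }|y-x|_1\le j_0-j .
$$
The tests (a) at $y$ vanish by \eqref{critical}, so they vanish
identically. Thus $\ip{\psi(y)}{F(\cdot)\psi(y)}$ is constant, which is
the case $j=0$.

For the induction step, let $|y-x|_1\le j_0-j-1$ and $f\in\cF_j$. Then
$f$ vanishes at $D_y\psi$, at its unit shifts, and at $D_{y\pm e}\psi$.
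Since $f(D_{y+e}\psi)=0$, the corresponding test (b) at $y$ vanishes
identically. Since $f(D_{y-e}\psi)=0$, so does the corresponding test
(c) at $y-e$. Hence $f(T_v^{\pm1}D_y\psi)=0$ for all rows with values in
$\cV$, and $D_y\psi\in Z_{j+1}(E)$.

Taking $j=j_0$ and using Proposition \ref{algebra}, we get $\psi(x)=0$,
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{box}]
Let $\omega$ satisfy the conclusion of Lemma \ref{few} for all
$\ell\le R\le R_0$. Suppose that $\psi$ is a critical solution in
$\Lambda_{R_0}$ with $E\notin\cE$ and $\psi(0)\ne0$, and let
$n(R)=|\supp\psi\cap\Lambda_R|$. Lemmas \ref{few} and \ref{many},
applied to $\psi|_{\Lambda_R}$, give
$$
n(R-2\ell)\le C'\big(1+n(R)-n(R-2)\big),\qquad 2\ell\le R\le R_0,
$$
with $C'$ independent of $R_0$. A solution in $\Lambda_R$ is determined
by its values outside $\Lambda_{R-2}$, so $n(R)-n(R-2)\ge1$. Therefore
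$$
n(R)\ge\Big(1+\frac1{2C'}\Big)\,n(R-2\ell).
$$
Since $n(0)=1$ and $n(R)\le(2R+1)^d$, this is impossible when $R_0$ is
large enough.
\end{proof}

\section{Absolute continuity}\label{s.ac}

It remains to combine Propositions \ref{singular} and \ref{box}, and to
check that the exceptional energies carry no mass.

\begin{proof}[Proof of Theorem \ref{main}]
The matrices $F(t)$ are Hermitian, so $\C^m$ is an orthogonal sum of
subspaces on which $F$ is irreducible. The operator $H$ and the measure
$\nu$ split accordingly, and we may assume that $F$ is irreducible. If
$F$ is constant, then $m=1$ and $\nu$ is a translate of the convolution
of $d$ arcsine laws. So let $F$ be nonconstant.

The law of $\omega|_{\Lambda_{R_0}}$ is absolutely continuous. By
Proposition \ref{box}, almost surely there is no critical solution with
$E\notin\cE$ and $\psi(0)\ne0$. Proposition \ref{singular} then gives
$\nu(N\setminus\cE)=0$ for every Borel set $N$ of Lebesgue measure zero.

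Atoms are excluded by the argument of Delyon and Souillard \cite{DS}.
The restriction of an eigenfunction to $\Lambda_R$ is determined by its
values outside $\Lambda_{R-2}$. So the compression of $\one_{\{E\}}(H)$
to $\Lambda_R$ has rank, and hence trace, at most
$m|\Lambda_R\setminus\Lambda_{R-2}|$. The expected trace is
$|\Lambda_R|\,\nu(\{E\})$. Letting $R\to\infty$ gives $\nu(\{E\})=0$,
and so $\nu(\cE)=0$.
\end{proof}

\section{Fractional moments}\label{s.moments}

Because Proposition \ref{box} concerns a box of fixed size, it has a
quantitative form. We now work under the hypotheses of Theorem
\ref{moments}. Splitting $H$ as in the previous section, we may again
assume that $F$ is irreducible and nonconstant. Fix a compact interval
$J$ disjoint from $\cE$, and write $\Lambda=\Lambda_{R_0}$. The failure
of $\psi:\Lambda\to\C^m$ to be a critical solution is measured by
$$
\Xi(\omega,E,\psi)=\sum_{x\in\Lambda_{R_0-1}}\big|((H-E)\psi)(x)\big|
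+\sum_{x\in\Lambda}\sum_{i=1}^k
\big|\ip{\psi(x)}{\partial_iF(\omega_x)\psi(x)}\big| .
$$

\begin{lemma}\label{loj}
There are $b\ge1$, $c>0$, $C<\infty$ and events $\cB_\delta$,
$0<\delta<1$, with $\pr(\cB_\delta)\le C\delta$, such that outside
$\cB_\delta$ we have
$$
\Xi(\omega,E,\psi)\ge c\,\delta^b
\qquad\text{whenever }E\in J,\ \|\psi\|\le1,\ |\psi(0)|\ge\delta .
$$
\end{lemma}

\begin{proof}
Let $\cB$ be the set of $\omega\in Q^\Lambda$ for which there are
$E\in J$ and $\psi$ with $\|\psi\|\le1$, $\psi(0)\ne0$ and $\Xi=0$. This
set is bounded and subanalytic. By Proposition \ref{box} it has measure
zero, and so has positive codimension. Its $\delta$-neighborhood
$\cB_\delta$ therefore has volume $O(\delta)$; see \cite{YC}, Chapter 5.

The \L{}ojasiewicz inequality (\cite{BM}, Theorem 6.4) states that if
$f,h$ are continuous subanalytic functions on a compact subanalytic set
and $h$ vanishes wherever $f$ does, then $|f|\ge c|h|^\alpha$ for some
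$c,\alpha>0$. Apply it on $Q^\Lambda\times J\times\{\|\psi\|\le1\}$ to
$f=\Xi$ and $h=|\psi(0)|\min(1,\dist(\omega,\cB))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Fix $z=E+i\eta$ with $E\in J$ and $\eta>0$. No constant below depends on
$z$. Let $\theta(\lambda)$ be the supremum of
$\pr(|\ip\alpha{G\beta}|>\lambda)$ over the standard basis vectors
$\alpha,\beta$ of $\ell^2(\Z^d;\C^m)$. Set $n=m(|\Lambda|+1)$ and
$\kappa=1/(4b+6)$. We claim that
\begin{equation}\label{recursion}
\theta(\lambda)\le n^2\,\theta(\lambda^{1+\kappa})+C\lambda^{-\kappa},
\qquad\lambda\ge2 .
\end{equation}

It is enough to prove this for large $\lambda$, and by translation
invariance we may assume that $\alpha$ sits at the origin. Let $M$ be
the compression of $G$ to the union of $\Lambda$ and the site of
$\beta$, and let $\phi=M\beta$. The matrix $M$ has at most $n$ rows, so
$$
\pr(\|M\|>n\lambda^{1+\kappa})\le n^2\,\theta(\lambda^{1+\kappa}).
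$$
With $\delta=\lambda^{-\kappa}/n$, it remains to bound the probability
of the event
\begin{equation}\label{event}
|\phi(0)|>\lambda,\qquad\|M\|\le n\lambda^{1+\kappa},\qquad
\omega\notin\cB_\delta .
\end{equation}

On this event, Lemma \ref{loj} applies to
$\psi=\phi|_\Lambda/(n\lambda^{1+\kappa})$. The vector
$(H-E)G\beta=\beta+i\eta G\beta$ has norm at most $2$. So the first sum
in $\Xi$ is $O(1/\lambda)$, which is much smaller than $\delta^b$. Hence
there are $x\in\Lambda$ and $i\le k$ such that
\begin{equation}\label{large}
|\ip\phi\chi|\ge c\lambda^{2-b\kappa},
\end{equation}
where $\chi$ equals $\partial_iF(\omega_x)\phi(x)$ at $x$ and vanishes
elsewhere. As in Section \ref{s.averaging}, let $t$ be the $i$th
coordinate of $\omega_x$. Then $\dot\phi=-M\chi$, whereas
$\ip\phi\chi=\ip\beta{M^*\chi}$. To compare the two, note that
$Y=(M-M^*)/2i$ is positive semidefinite, so that
$$
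\|Y\chi\|^2\le\|Y\|\,\ip\chi{Y\chi}\le\|M\|\,\|\chi\|\,\|M\chi\| .
$$
The same bound holds trivially for $\|M\chi\|^2$. Therefore
$$
|\ip\phi\chi|^2\le\|M^*\chi\|^2\le9\,\|M\|\,\|\chi\|\,\|M\chi\|
\le C\lambda^{2+2\kappa}\|\dot\phi\| .
$$
By \eqref{large}, the real or imaginary part $\xi$ of some entry of
$\phi$ satisfies
\begin{equation}\label{fast}
|\xi|\le n\lambda^{1+\kappa},\qquad
|\dot\xi|\ge c\lambda^{2-(2b+2)\kappa}.
\end{equation}

Fix $x$, $i$ and $\xi$, and freeze all parameters except $t$. The matrix
$M^{-1}$ is the sum of $F(\omega_x)$, placed at $x$, and a matrix that
does not depend on $t$. By Lemma \ref{finite}, $\xi$ has a bounded
number of intervals of monotonicity. Within each of them, the set where
\eqref{fast} holds has measure at most
$C\lambda^{-1+(2b+3)\kappa}=C\lambda^{-1/2}$. Since $\omega_x$ has a
bounded density and there are boundedly many choices of $x,i,\xi$, the
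event \eqref{event} has probability at most $C\lambda^{-1/2}$. This
proves \eqref{recursion}.

We have $\theta(\lambda)=0$ for $\lambda\ge1/\eta$, so iterating
\eqref{recursion} gives
$$
\theta(\lambda)\le C\sum_{j\ge0}n^{2j}\lambda^{-\kappa(1+\kappa)^j}
\le C'\lambda^{-\kappa},\qquad\lambda\ge2 .
$$
The moment bound follows for every $s<\kappa$. Finally, using
$\|G\|\le1/\eta$ once more,
$$
\nu([E-\eta,E+\eta])\le2\eta\,\ev\im\tr G(z)(0,0)
\le2m\,\eta^s\,\ev\|G(z)(0,0)\|^s\le C\eta^s ,
$$
which is the last claim of the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large
disorder and at extreme energies: an elementary derivation.
\emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem{BM} E. Bierstone and P. Milman. Semianalytic and subanalytic
sets. \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{BS} M. Birman and M. Solomyak. Remarks on the spectral shift
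function. \emph{J. Soviet Math.} 3 (1975), 408--419.

\bibitem{B} J. Bourgain. An approach to Wegner's estimate using
subharmonicity. \emph{J. Stat. Phys.} 134 (2009), 969--978.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli. Anderson
localization for Bernoulli and other singular potentials.
\emph{Comm. Math. Phys.} 108 (1987), 41--66.

\bibitem{CS} W. Craig and B. Simon. Log H\"older continuity of the
integrated density of states for stochastic Jacobi matrices.
\emph{Comm. Math. Phys.} 90 (1983), 207--218.

\bibitem{DS} F. Delyon and B. Souillard. Remark on the continuity of the
density of states of ergodic finite difference operators.
\emph{Comm. Math. Phys.} 94 (1984), 289--291.

\bibitem{D} J. L. Doob. A relativized Fatou theorem.
\emph{Proc. Nat. Acad. Sci. USA} 45 (1959), 215--222.

\bibitem{DM} L. van den Dries and C. Miller. Geometric categories and
o-minimal structures. \emph{Duke Math. J.} 84 (1996), 497--540.

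\bibitem{ES} A. Elgart and D. Schmidt. Eigenvalue counting inequalities,
with applications to Schr\"odinger operators. arXiv:1306.3459.

\bibitem{ESS} A. Elgart, M. Shamis and S. Sodin. Localisation for
non-monotone Schr\"odinger operators. \emph{J. Eur. Math. Soc.} 16
(2014), 909--924. arXiv:1201.2211.

\bibitem{EH} L. Erd\H{o}s and D. Hasler. Anderson localization for
random magnetic Laplacian on $\Z^2$. arXiv:1101.2139.

\bibitem{GM} I. Goldsheid and G. Margulis. Lyapunov indices of a product
of random matrices. \emph{Russian Math. Surveys} 44:5 (1989), 11--71.

\bibitem{HK} P. Hislop and F. Klopp. The integrated density of states
for some random operators with nonsign definite potentials.
\emph{J. Funct. Anal.} 195 (2002), 12--47.

\bibitem{KMM} W. Kirsch, B. Metzger and P. M\"uller. Random block
operators. arXiv:1009.3795.

\bibitem{LT} C. Liaw and S. Treil. Matrix measures and finite rank
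perturbations of self-adjoint operators. arXiv:1806.08856.

\bibitem{NS} P. Neu and R. Speicher. Random matrix theory for CPA:
generalization of Wegner's $n$-orbital model. arXiv:cond-mat/9410063.

\bibitem{P} A. Poltoratski. The boundary behavior of pseudocontinuable
functions. \emph{St. Petersburg Math. J.} 5 (1994), 389--406.

\bibitem{W} F. Wegner. Bounds on the density of states in disordered
systems. \emph{Z. Phys. B} 44 (1981), 9--15.

\bibitem{YC} Y. Yomdin and G. Comte. \emph{Tame Geometry with
Application in Smooth Analysis.} Lecture Notes in Math. 1834, Springer,
2004.

\end{thebibliography}

\end{document}
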